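\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\nexp}{\textup{NExpTime}}
\newcommand{\Pow}{\mathsf{Pow}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Probe}{\mathsf{Probe}}
\newcommand{\Round}{\mathsf{Round}}
\newcommand{\Body}{\mathsf{Body}}

\title{Reachability in One-Dimensional Pushdown Vector Addition Systems is NExpTime-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of reachability in one-dimensional Pushdown Vector Addition Systems, or equivalently in one-dimensional Grammar Vector Addition Systems (1-GVAS). Bizi\`ere and Czerwi\'nski proved the problem decidable, but no primitive recursive algorithm was known, and the best lower bound was PSpace-hardness. We show that the problem is \nexp-complete, and that so is coverability. Hardness holds already for thin 1-GVAS. The proofs also settle two conjectures of Bizi\`ere and Czerwi\'nski. Smallest derivations have doubly-exponential size in the worst case, which refutes the conjectured exponential bound, and reachability sets have computable semilinear representations, as they predicted.
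\end{abstract}

\section{Introduction}\label{sec:intro}

A pushdown and a collection of nonnegative counters are two standard ways of giving a finite automaton unbounded memory. The first models recursion and the second models concurrency. For each of them alone the cost of deciding reachability is known. It is polynomial for pushdown automata, and the problem is Ackermann-complete for Vector Addition Systems with States (VASS)~\cite{LS19,CO21,Ler21}. Pushdown Vector Addition Systems (PVAS) have both kinds of memory, and their complexity has remained unknown even with a single counter. One reason is that one counter and a pushdown already produce finite reachability sets of Ackermannian size. An efficient algorithm therefore needs an argument that such large values, though reachable, are never needed on the way to a small target. This paper gives such an argument and a matching lower bound.

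\paragraph*{Related research}
Following Leroux, Sutre and Totzke~\cite{LST15}, PVAS are usually studied in the form of Grammar Vector Addition Systems (GVAS), which are context-free grammars generating sequences of counter updates. The usual translations between grammars and pushdown automata take polynomial time and preserve the dimension. For dimension one (1-GVAS), coverability is in ExpSpace~\cite{LST15} and is PSpace-hard~\cite{EHL21}. The latter was also the best lower bound for reachability.

Atig and Ganty~\cite{AG11} proved reachability decidable for GVAS of finite index. These include the \emph{thin} GVAS, in which no nonterminal derives a word containing two copies of itself. Bizi\`ere and Czerwi\'nski~\cite{BC25} proved it decidable for all 1-GVAS, by turning every 1-GVAS into an equivalent thin one of triply-exponential size. Guttenberg, Keskin and Meyer~\cite{GKM26} then obtained decidability in every dimension, with a hyper-Ackermannian algorithm. For thin 1-GVAS of index $k$, Xue and Fu~\cite{XF26} placed reachability in the fast-growing class $\mathbf{F}_{2k}$, improving the bound $\mathbf{F}_{6k-4}$ that follows from~\cite{GCL25}. The resulting bound for general 1-GVAS is Ackermannian. Both~\cite{BC25} and~\cite{XF26} leave open whether the problem is elementary, even in the thin case.

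\paragraph*{Our contribution}
We close the gaps for both reachability and coverability.

\begin{theorem}\label{thm:main}
The reachability and coverability problems for 1-GVAS are \nexp-complete. Both are \nexp-hard already for thin 1-GVAS.
\end{theorem}

In~\cite[Section~7]{BC25} it is conjectured that reachability in thin 1-GVAS always has witnesses of exponential size. The correct bound is one exponential higher, and it holds without thinness.

\begin{theorem}\label{thm:size}
Every positive instance of the reachability problem for 1-GVAS has a witnessing derivation of size at most doubly-exponential in the size of the instance. Conversely, for every $m\ge2$ there is a thin 1-GVAS of size polynomial in $m$ in which $0$ reaches $0$, but only by derivations of size at least $2^{2^m}$.
\end{theorem}

We also confirm the conjecture on reachability sets from the same section, again for all 1-GVAS.

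\begin{theorem}\label{thm:semilinear}
Given a 1-GVAS and $a\in\N$, one can compute a semilinear representation of the set of values reachable from $a$.
\end{theorem}

The new part of Theorem~\ref{thm:semilinear} is computability. Semilinearity alone follows from the decomposition into periodic sets in~\cite[Section~4]{LPSS19}, because submonoids of $\N$ are finitely generated.

The upper bounds do not pass through thin grammars. They rest on one lemma: a derivation that increases the counter by more than an exponential amount can be simplified so that it ends slightly lower. For the lower bound we store an exponentially long word in one counter value and read it by weak multiplications with ratios very close to~$1$.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} states the key lemmas and derives the three theorems from them. Sections~\ref{sec:lowering}--\ref{sec:far} prove the lemmas behind the upper bounds, and Section~\ref{sec:hard} proves the lower bounds. Section~\ref{sec:future} lists some open questions.

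\section{Preliminaries}\label{sec:prelim}

\paragraph*{GVAS and reachability}
A \emph{1-GVAS} is a context-free grammar whose terminals are integers, written in binary. The \emph{effect} of a word over $\Z$ is the sum of its letters. The word is \emph{valid at} $x\in\N$ if each of its prefixes has effect at least $-x$. For a nonterminal $X$, let $\Eff(X)$ be the set of effects of all terminal words derived from $X$.

A \emph{triple} $(X,x,y)$ consists of a nonterminal $X$, its \emph{label}, and of an \emph{input} $x\in\N$ and an \emph{output} $y\in\N$. Its effect is $y-x$. It is \emph{valid} if $X$ derives a word of effect $y-x$ that is valid at $x$. A derivation of such a word is a \emph{witness} of the triple. It also witnesses every \emph{shift} $(X,x+s,y+s)$ with $s\in\N$.

Let $S$ be the initial nonterminal and let $a,b\in\N$ be given in binary. The \emph{reachability problem} asks whether $(S,a,b)$ is valid. The \emph{coverability problem} asks whether $(S,a,b')$ is valid for some $b'\ge b$. Coverability reduces to reachability, preserving thinness, by appending a nonterminal that generates $(-1)^*$. The rule $S'\to a\,S\,(-b)$ reduces reachability to the case $a=b=0$.

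Except in Section~\ref{sec:hard}, grammars are in \emph{normal form}: each rule is $X\to YZ$ with nonterminals $Y,Z$, or $X\to z$ with $z\in\{-1,0,1\}$, and each nonterminal derives a terminal word. This is achieved in polynomial time, large terminals being generated by repeated doubling. We write $n$ for the number of nonterminals. A quantity is \emph{exponential} if it is at most $2^{\poly(n)}$, for a polynomial independent of the grammar.

\paragraph*{Derivations, contexts and cycles}
An \emph{$X$-derivation} is a binary tree labelled by nonterminals, with root label $X$, in which inner nodes follow binary rules and each leaf carries a terminal rule for its label. Its \emph{size} is its number of nodes, and its \emph{yield} is the word of terminals at its leaves. Effect and validity of a derivation refer to its yield.

A \emph{context} is defined in the same way, except that one leaf, the \emph{hole}, carries no rule. Its \emph{left} and \emph{right effects} are the sums of the terminals on the two sides of the hole, and its \emph{global effect} is their sum. An \emph{$X$-cycle} is a context whose root and hole are both labelled $X$. It can be inserted any number of times at a node labelled $X$.

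\paragraph*{Reverse of a GVAS}
Reversing all right-hand sides and negating all terminals gives the \emph{reverse} grammar, in which $(X,y,x)$ is valid exactly when $(X,x,y)$ is valid in the original one. The words ``by symmetry'' refer to this operation. A nonterminal $X$ is \emph{rising} if some $X$-cycle has nonnegative left effect and positive global effect. It is \emph{falling} if it is rising in the reverse grammar. Similar cycles drive the pumping arguments of~\cite{BC25}.

\paragraph*{Programs}
We describe large derivations by straight-line programs. A \emph{program} is a list of derivations and contexts in which each item is
\begin{itemize}
\item a derivation or context with one node, or
\item a context whose root has as its children the hole and an earlier derivation, in either order, or
\item an earlier context with an earlier item plugged into its hole.
\end{itemize}
Items are written down by references to earlier items. In a program of length $m$ all items have size at most $3^m$. The effect and the least prefix effect of a concatenation are determined by those of its factors. We can thus compute these numbers for every item, on each side of the hole in the case of contexts, in time polynomial in $m$ and $n$. In particular we can check whether an item witnesses a given triple. The $k$-th power of a cycle costs $O(\log(k+2))$ further items, by repeated squaring.

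\paragraph*{Two known results}
We use small solutions of integer programs. The following form is obtained from~\cite{Pap81} by adding slack variables.

\begin{proposition}[\cite{Pap81}]\label{prop:ilp}
Consider $m$ linear equations and non-strict inequalities in $k$ unknowns, whose coefficients and constants are integers of absolute value at most $a\ge1$. If there is a solution in $\N^k$, then there is one with all entries at most $(k+m)(ma)^{2m+1}$.
\end{proposition}

A \emph{2-VASS} is a finite automaton whose transitions add vectors from $\Z^2$ to two counters, which must stay nonnegative.

\begin{proposition}[{\cite[Theorem~1]{BFG15}}]\label{prop:lps}
Consider a 2-VASS with $s$ states and updates of absolute value at most $m$. If one configuration reaches another, then it does so along a path $\alpha_0\beta_1^{k_1}\alpha_1\cdots\beta_l^{k_l}\alpha_l$, where the $\beta_i$ are cycles of the automaton and $\alpha_0\beta_1\alpha_1\cdots\beta_l\alpha_l$ has length at most $(s+m)^{O(1)}$.
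\end{proposition}

\paragraph*{The constant $C$}
The next lemma collects routine consequences of the proof of Parikh's theorem. It is proved in Appendix~\ref{app:constant}.

\begin{lemma}\label{lem:constant}
There is a computable exponential integer $C\ge\max(n,2)$ such that the following hold in the grammar and in its reverse.
\begin{enumerate}[(a)]
\item If $\Delta\in\Eff(X)$ and $\Delta\ge C$, then there is $p\in[1,C]$ such that $\Eff(X)$ contains all $\Delta'\ge C$ with $\Delta'\equiv\Delta\pmod p$.
\item Each $\Delta\in\Eff(X)$ is the effect of an $X$-derivation of size at most $C(|\Delta|+1)$. This derivation either has size at most $C$, or arises from one of size at most $C$ by inserting at one node a power of a cycle of size at most $C$. If $X$ is rising and $\Delta\ge0$, it can moreover be chosen valid at $C$.
\item If an $X$-derivation of effect $\Delta$ contains the label $Y$, and $p\ge1$, then some $X$-derivation of size at most $Cp$ contains $Y$ and has effect congruent to $\Delta$ modulo $p$.
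\item If $Y$ derives a word containing $Y$ and, at another position, $Z$, then $Y$ derives a word consisting of these two occurrences and at most $C$ terminals.
\end{enumerate}
\end{lemma}

\section{Overview}\label{sec:overview}

We aim to show that witnesses can be built by programs of exponential length. The first step is to stop expanding a derivation at nodes whose validity is guaranteed by Lemma~\ref{lem:constant}.

\paragraph*{Free triples and sketches}
A triple $(X,x,y)$ is \emph{free} if $y-x\in\Eff(X)$ and at least one of the following holds:
\begin{enumerate}[(F1)]
\item $\max(x,y)\ge C(|y-x|+1)$;
\item $X$ is rising and $C\le x\le y$;
\item $X$ is falling and $C\le y\le x$.
\end{enumerate}
Every free triple has a witness of the form described in Lemma~\ref{lem:constant}(b). Under (F1) the yield has at most $\max(x,y)$ letters from $\{-1,0,1\}$, so the counter cannot become negative. Case (F2) is the last sentence of (b), and (F3) is symmetric. Shifts of free triples are free.

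A \emph{sketch} is a finite binary tree whose nodes carry triples, subject to two conditions. An inner node $(X,x,y)$ has children $(Y,x,c)$ and $(Z,c,y)$ for some rule $X\to YZ$. A leaf $(X,x,y)$ is free, or else $X\to y-x$ is a rule. Replacing the free leaves by witnesses shows that a triple is valid if and only if it is the root of a sketch.

The \emph{weight} of a sketch is its number of nodes plus the sum of the absolute values of the effects of its leaves. A sketch is \emph{optimal} if no sketch with the same root triple is lighter. We often use three simple facts. Shifting all triples of a sketch gives a sketch of the same weight. Subtrees of optimal sketches are optimal. In an optimal sketch every free node is a leaf, by the triangle inequality. All these notions are invariant under reversal.

\paragraph*{Lowering the output}
Put $E=2nC^2$. The following lemma is the core of the upper bound.

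\begin{lemma}\label{lem:lowering}
For every integer $J\ge C$ there is a computable integer $K(J)$, with $C\le K(J)\le 2^{\poly(n)}J^2$, such that the following holds. For every sketch $\tau$ of a triple $(X,x,y)$ with $y-x\ge K(J)$ there is $e\in[1,E]$ such that, for all $j\in[1,J]$, the triple $(X,x,y-je)$ has a sketch lighter than $\tau$.
\end{lemma}

By symmetry, if $x-y\ge K(J)$ then the input can be lowered in the same way. Having all the multiples $je$ available lets us match two independent modifications of a sketch. This strongly restricts optimal sketches. Put $K=K(E)$, and call a triple \emph{small} if its input and output are at most $CK$.

\begin{lemma}\label{lem:shape}
Let $\tau$ be an optimal sketch.
\begin{enumerate}[(a)]
\item No node of $\tau$ has one child of effect at least $K$ and another of effect at most $-K$. In particular, if $(X,x,y)$ has children $(Y,x,c)$ and $(Z,c,y)$, then $c<\max(x,y)+K$.
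\item For each integer $B\ge1$ there is $T(B)\le2^{\poly(n)}B^2$, independent of $\tau$, with the following property. If the root of $\tau$ is small and all nodes $(X,x,y)$ on a path from the root satisfy $\min(x,y)<B$, then they all satisfy $\max(x,y)<T(B)$.
\end{enumerate}
\end{lemma}

\paragraph*{Far from the axes}
Thus, going down from a small root, counter values stay exponential until both of them reach $B$. From there on we distinguish two cases. A sketch is \emph{wide} if it has more than $2^n$ nodes of effect at least $C$, none an ancestor of another. Otherwise it is \emph{narrow}. A wide sketch reveals a way to multiply the counter repeatedly, which gives a short witness.

\begin{lemma}\label{lem:wide}
Let $\lambda\ge1$ be an integer. If $(X,x,y)$ has a wide sketch, $0\le y-x\le2^\lambda$ and $x\ge8C^4\lambda$, then $(X,x,y)$ has a witness of size polynomial in $C$ and $2^\lambda$.
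\end{lemma}

A narrow sketch consists essentially of exponentially many runs of a 2-VASS. This case is the only source of doubly-exponential counter values.

\begin{lemma}\label{lem:narrow}
Let $\tau$ be an optimal narrow sketch of $(X,x,y)$, where $y-x\ge K$. Suppose that a program contains witnesses of all small free triples and of all small triples occurring strictly below the root of $\tau$. Then it can be extended by at most $2^{\poly(n)}\log(y+2)$ items so that it contains a witness of $(X,x,y)$.
\end{lemma}

These lemmas combine as follows.

\begin{proposition}\label{prop:program}
Some program of exponential length contains a witness of every valid small triple.
\end{proposition}

\begin{proof}
By the bound on $T$, we can choose $\lambda$ polynomial in $n$ such that $B=8C^4K\lambda$ satisfies $T(B)+K\le2^\lambda$.

There are exponentially many small triples. Begin the program with witnesses of the free ones, which have exponential size. Then treat the valid small triples in order of nondecreasing weight of their optimal sketches. It suffices to show that each costs exponentially many new items. Let $\tau$ be an optimal sketch of the current triple. All small triples strictly below its root have already been treated.

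The \emph{top} of $\tau$ consists of the nodes all of whose strict ancestors satisfy $\min(x,y)<B$. By Lemma~\ref{lem:shape}, all counter values in the top are below $T(B)+K\le2^\lambda$. So only exponentially many distinct triples occur there, and we build one witness for each of them.

Consider first a node $(X,x,y)$ of the top that has no child in the top. If it is a leaf of $\tau$, it has a witness of exponential size. Otherwise $\min(x,y)\ge B\ge CK$ and the node is not free, so $|y-x|\ge K$. By symmetry assume $y-x\ge K$. Lemma~\ref{lem:wide} or Lemma~\ref{lem:narrow}, applied to the subtree of this node, gives a witness at exponential cost. The remaining triples of the top are handled bottom-up. Each new one costs two items, given witnesses for its children.
\end{proof}

\paragraph*{Lower bounds}
These are stated in the last lemma, whose proof is independent of the others.

\begin{lemma}\label{lem:hard}
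\begin{enumerate}[(a)]
\item For each $m\ge2$ there is a thin 1-GVAS of size polynomial in $m$ in which $(S,0,0)$ is valid and all its witnesses have size at least $2^{2^m}$.
\item Coverability for thin 1-GVAS is \nexp-hard under polynomial-time reductions.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:size}]
Reduce to the validity of the small triple $(S,0,0)$ in a grammar in normal form. If it is valid, then by Proposition~\ref{prop:program} it has a witness built by a program of exponential length. Such a witness has doubly-exponential size, and the program can be guessed and checked in exponential time. The lower bounds follow from Lemma~\ref{lem:hard} and the reduction from coverability to reachability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semilinear}]
Let $R$ be the set of values reachable from $a$. Put $P=E!$ and $b_0=a+K(P)$. Lemma~\ref{lem:lowering}, with $J=P$ and $j=P/e$, shows that $b\in R$ and $b\ge b_0$ imply $b-P\in R$. Let $R'$ be the intersection of $R$ with a residue class modulo $P$. Then $R'$ is either finite or contains all members of the class from $b_0$ on. As reachability is decidable, it suffices to decide which case holds and to bound $R'$ in the finite case.

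A product with a finite automaton gives a 1-GVAS whose set of values reachable from $a$ is $R'$. We run two searches in parallel. The first looks for a value that is not coverable from $a$. It succeeds exactly when $R'$ is finite, and then it provides a bound.

The second uses~\cite[Section~3]{LPSS19}. There, witnesses annotated with their counter values are equipped with a well-quasi-order $\preceq$, which is decidable from its inductive definition. If $s\preceq t$, then the input-output pair of $t$ exceeds that of $s$ by a vector in $\N^2$. The Amalgamation Theorem of that paper states that if $s\preceq t_1$ and $s\preceq t_2$ with excesses $\delta_1$ and $\delta_2$, then $s\preceq t$ with excess $\delta_1+\delta_2$ for some $t$. Hence $R'$ is infinite if and only if there are $s\preceq t$, both rooted at the initial nonterminal with input $a$, that have different outputs. The second search looks for such a pair.
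\end{proof}

\section{Proof of Lemma~\ref{lem:lowering}}\label{sec:lowering}

The idea is to find a path along which the effect decreases gradually, and to the right of which the counter is high. Such a path offers many independent ways of lowering the output a little, and many of them lower it by the same amount.

\subsection{A minimal counterexample}

The \emph{rank} of $X$ is the number of nonterminals that occur in words derived from $X$, counting $X$ itself. Ranks lie in $[1,n]$ and do not increase down a sketch. If a node labelled $X$ has a descendant whose label $Z$ has the same rank, then $Z$ derives a word containing $X$. Put
\[
H=JE,\qquad L=C+H,\qquad W=H(nC+1)L,\qquad K_r=(5C)^rW,\qquad K(J)=K_n .
\]
Call a sketch \emph{lowerable} if it satisfies the conclusion of the lemma. We show that a sketch is lowerable whenever its root has rank $r$ and effect at least $K_r$.

Suppose not. Let $\tau$ be a counterexample of least weight, and let $r$ be the rank of its root. Then $\tau$ is optimal, since a lighter sketch of the same triple would be lowerable and would make $\tau$ lowerable. Put $U=K_{r-1}$, so that $U\ge W\ge L$. Call a node \emph{high} if its effect exceeds $K_r-W$. The output of a high node is at least its effect, hence at least $4CU$. Since $4CU-H\ge C(U+1)$, condition (F1) gives:
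\begin{equation}\label{eq:room}
\text{if $\Delta\in\Eff(Z)$, $|\Delta|\le U$ and $y\ge4CU-H$, then $(Z,y-\Delta,y)$ is free.}
\end{equation}

\begin{claim}\label{cl:leaf}
A leaf of effect at least $L$ is lowerable.
\end{claim}

\begin{proof}
Such a leaf $(X,x,y)$ is free by (F1) or (F2). Take $p$ from Lemma~\ref{lem:constant}(a). For $j\le J$ we have $y-x-jp\ge L-H=C$, so this number is in $\Eff(X)$. Conditions (F1) and (F2) are both preserved when $y$ decreases but stays at least $x$. So $(X,x,y-jp)$ is a lighter free leaf, and $e=p$ works.
\end{proof}

\subsection{Constructing the path}

A path $v_0,\dots,v_i$ from the root of $\tau$ is \emph{good} if $v_0,\dots,v_{i-1}$ are high and each of its steps is of one of two kinds:
\begin{itemize}
\item it goes to the left child, and the right child has effect in $[-U,L-1]$;
\item it goes to the right child, and the left child has effect less than $C$.
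\end{itemize}
By~\eqref{eq:room}, the right children hanging off a good path are free, hence leaves. They remain free if their counter values decrease by at most $H$.

\begin{claim}\label{cl:extend}
A good path that ends in a high node can be extended by one step to a good path.
\end{claim}

\begin{proof}
Let $v=(X,x,y)$ be the last node. Neither the subtree of $v$ nor that of its right child is lowerable. Indeed, lowering its output by $je\le H$ only requires us to lower by $je$ the outputs along the path and the counter values of the leaves hanging to its right. This would make $\tau$ lowerable.

By Claim~\ref{cl:leaf}, $v$ is therefore not a leaf. Let its children be $(Y,x,c)$ and $(Z,c,y)$, and put $\Delta=y-c$.

\emph{Case 1: $\Delta<-U$.} By the symmetric form of Lemma~\ref{lem:constant}(a), there is $p\in[1,C]$ such that $\Eff(Z)$ contains all $\Delta'\le-C$ congruent to $\Delta$ modulo $p$. Consider any sketch of a triple $(Y,x,c')$ with $c'>y+U$ that is lighter than $\tau$. Its effect exceeds $K_r-W+U\ge K_r$, so it is lowerable by the choice of $\tau$. Taking $j=p$ decreases $c'$ by a positive multiple of $p$ that is at most $H$, and it decreases the weight.

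Start from the left subtree of $v$ and repeat this as long as $c'>y+U$. We end with a lighter sketch of $(Y,x,c')$, where $c'\equiv c\pmod p$ and $C\le U-H<c'-y\le U$. By~\eqref{eq:room}, $(Z,c',y)$ is free. As a leaf it weighs less than the right subtree of $v$. Replacing both subtrees of $v$ contradicts the optimality of $\tau$.

\emph{Case 2: $-U\le\Delta<L$.} Extend the path to the left child.

\emph{Case 3: $L\le\Delta\le U$.} The right child is free by~\eqref{eq:room}. It is thus a leaf, and it is lowerable by Claim~\ref{cl:leaf}. This is a contradiction.

\emph{Case 4: $\Delta>U$.} If $Z$ had rank below $r$, the right subtree would be lowerable, because $U=K_{r-1}$. So $Z$ and $X$ both have rank $r$, and $Z$ derives a word $\alpha YZ\beta$ with terminal words $\alpha,\beta$. Suppose that $c-x\ge C$. By Lemma~\ref{lem:constant}(a) the set $\Eff(Y)$ is unbounded from above, so $Z$ is rising. As $C\le c\le y$, the right child is free by (F2), which gives a contradiction as in Case~3. Hence $c-x<C$, and we extend the path to the right child.
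\end{proof}

The root is high and $\tau$ is finite. We thus obtain a good path $v_0,\dots,v_m$ whose last node is not high.

\subsection{Lowering along the path}

A node of the path is a \emph{record} if its effect is smaller than the effects of all earlier nodes. Both $v_0$ and $v_m$ are records, and their effects differ by at least $W$. A step decreases the effect by less than $L$, so consecutive records differ by less than $L$. There are therefore at least $W/L=H(nC+1)$ records before $v_m$. Form $H$ disjoint blocks, each of $nC+1$ consecutive such records. In each block we find a \emph{modification} of $\tau$ with a \emph{value} in $[1,E]$.

Suppose first that two consecutive records of the block differ by at least $2C$. Then the step entering the later one decreases the effect by at least $2C$. This step must go to the left, past a right leaf $(Z,c,y)$ of effect $\Delta\ge2C$. By Lemma~\ref{lem:constant}(a), $\Delta-p\in\Eff(Z)$ for some $p\in[1,C]$. The modification changes the effect of this leaf to $\Delta-p$, and its value is $p$.

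Otherwise, any two records of the block differ by at most $2C\cdot nC=E$. Some $C+1$ of them have the same label. If their inputs were strictly increasing, this label would be rising and the last input would be at least $C$. The last of these nodes would then be free by (F2), although it is not a leaf. So the block has records $u$ above $u'$, with the same label, such that the input of $u'$ is at most that of $u$. The cycle between $u$ and $u'$ has nonpositive left effect, and its global effect is in $[1,E]$. The modification removes this cycle, and its value is the global effect.

Different blocks modify disjoint parts of $\tau$. Among the $H=JE$ modifications, some $J$ have the same value $e$. Given $j\in[1,J]$, perform $j$ of these and recompute all counter values from the unchanged input of the root. The effect of the root decreases by exactly $je$, and the weight decreases.

It remains to check that the result is a sketch. The removed cycles have nonpositive left effects, so no remaining node of the path gets a smaller input. Hence the subtrees hanging to the left of the path, and the subtree of $v_m$, are shifted by nonnegative amounts. The effect of each remaining node of the path decreases by at most $je\le H$, so its output also decreases by at most $H$. By~\eqref{eq:room}, all leaves hanging to the right are still free, including the modified ones. Thus $\tau$ is lowerable. This contradiction proves Lemma~\ref{lem:lowering}. \qed

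\section{Proof of Lemma~\ref{lem:shape}}\label{sec:shape}

\paragraph*{Part (a)}
Suppose that the children $(Y,x,c)$ and $(Z,c,y)$ of some node have effects of opposite signs and of absolute value at least $K=K(E)$. Apply Lemma~\ref{lem:lowering} to one subtree and its symmetric form to the other. This gives two numbers $e,e'\in[1,E]$. In each subtree we can then lower the larger counter value of the root by $s=ee'$, and get a lighter sketch.

If $c>x$, we obtain sketches of $(Y,x,c-s)$ and $(Z,c-s,y)$. If $c<x$, we obtain sketches of $(Y,x-s,c)$ and $(Z,c,y-s)$, which we shift to $(Y,x,c+s)$ and $(Z,c+s,y)$. In both cases the two new sketches fit under the same parent, contrary to optimality.

\paragraph*{Part (b)}
In this proof put
\[
J=nBK,\qquad H=JE,\qquad W=(H(nB+1)+1)K,
\]
\[
T=T(B)=K(J)+B+H+W+C(W+K+1).
\]
Suppose that some node of the path has a counter value at least $T$, and let $v$ be the first such node. By symmetry assume that this value is its output. It is less than $T+K$ by part~(a).

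Let $u_0,\dots,u_m=v$ be the longest segment of the path ending in $v$ on which all outputs exceed $T-W$. As $T-W\ge B$, all inputs on the segment are less than $B$. As $T-W\ge CK$, the node $u_0$ is not the root. Its parent has output at most $T-W$, so $u_0$ is a left child and shares its input with its parent. By part~(a), the output of $u_0$ is less than $T-W+K$, and each step of the segment increases the output by less than $K$.

Now call a node of the segment a record if its output exceeds all earlier outputs on the segment. There are at least $(W-K)/K=H(nB+1)$ records. Form $H$ disjoint blocks of $nB+1$ consecutive records. Each block contains two nodes with the same label and the same input. The output of the later one is larger by a number in $[1,J]$. Since $H=JE$, this number has the same value $e'$ in some $E$ blocks. We have found $E$ disjoint cycles on the segment, each with left effect $0$ and right effect $-e'$.

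The effect of $v$ is at least $T-B\ge K(J)$. By Lemma~\ref{lem:lowering} there is $e\in[1,E]$ such that the subtree of $v$ can be replaced by a lighter one whose output is smaller by $ee'$. Make this replacement and remove $e$ of the cycles. The triple at the start of the segment is unchanged, and so are all inputs on the segment. Its outputs decrease by at most $ee'\le H$.

Each right child hanging off the segment has an effect of absolute value at most $W+K$, and its new output is at least $T-W-H\ge C(W+K+1)$. It is therefore free by (F1) and can be taken as a leaf. We have obtained a lighter sketch with the same root, a contradiction. \qed

\section{Proofs of Lemmas~\ref{lem:wide} and~\ref{lem:narrow}}\label{sec:far}

The distinction between wide and narrow sketches is a quantitative relative of the one between infinite and finite ratio in~\cite{LST15}. The view of a branch of a derivation as a run with two counters also appears there, and in~\cite{AG11}.

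\subsection{Proof of Lemma~\ref{lem:wide}}

Put $\Delta=y-x$. If $\Delta\le7C^3\lambda$, then the triple is free by (F1) and we are done. Assume that $\Delta>7C^3\lambda$.

Mark more than $2^n$ pairwise incomparable nodes of effect at least $C$. The paths from the root to these nodes form a tree with more than $2^n$ leaves, so one of the paths passes through more than $n$ forks. Two of these forks have the same label $Y$. Below the upper one there is a marked node incomparable with the lower one. Let $Z$ be its label. By Lemma~\ref{lem:constant}(d), $Y$ derives a word consisting of $Y$, $Z$ and at most $C$ terminals. By Lemma~\ref{lem:constant}(a), there are $p\in[1,C]$ and $\Delta_Z\in[C,2C-1]$ with $\Delta_Z+p\N\subseteq\Eff(Z)$.

Take the $X$-derivation given by Lemma~\ref{lem:constant}(c) for $\Delta$, $Y$ and $p$. At a node labelled $Y$, insert $k=2C\lambda p$ copies of the derivation from $Y$ just described. This shows that $X$ derives a word with $k$ occurrences of $Z$ and at most $Cp+Ck\le3C^3\lambda$ terminals. If each $Z$ is given the effect $\Delta_Z$, the total effect $\Delta_0$ satisfies $|\Delta_0|\le7C^3\lambda$. Since $p$ divides $k$, also $\Delta_0\equiv\Delta\pmod p$. So $R=\Delta-\Delta_0$ is a positive multiple of $p$, and $R\le2^{\lambda+1}$.

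We distribute $R$ over the occurrences of $Z$ from left to right. Let $s_i$ be the amount given to the first $i$ occurrences, with $s_0=0$. The next occurrence gets the effect $\Delta_Z+s$, where $s$ is the largest multiple of $p$ with
\[
s\le\min(R-s_i,\ C+1+s_i/C).
\]
Its input is at least $x-3C^3\lambda+s_i\ge4C^2+s_i\ge C(\Delta_Z+s+1)$. Its triple is thus free by (F1), and we use the witness from Lemma~\ref{lem:constant}(b). Between the occurrences of $Z$ the counter is at least $x-3C^3\lambda\ge0$.

Unless $s_{i+1}=R$, we have $s\ge1+s_i/C$, that is, $s_{i+1}+C\ge(1+1/C)(s_i+C)$. If $s_k<R$, then $k\ge2C\lambda$ gives $s_k\ge C(4^\lambda-1)\ge2^{\lambda+1}$, which is impossible. So $s_k=R$, and we have built a witness of $(X,x,y)$. It has at most $3C^3\lambda+C(2Ck+R)$ leaves. \qed

\subsection{Proof of Lemma~\ref{lem:narrow}}

Call a small triple \emph{available} if the given program contains a witness of it, and fix one such witness for each available triple.

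\paragraph*{Trunk and twigs}
The \emph{trunk} of $\tau$ consists of the nodes $v$ such that all nodes from the root to $v$ have effect at least $K$. A \emph{twig} is a child of a trunk node that is not itself in the trunk. By Lemma~\ref{lem:shape}(a), the effect of a twig lies strictly between $-K$ and $K$. Every twig is a shift of an available triple. Indeed, a small twig is itself available. For any other twig, decrease both counter values until the larger equals $CK$; the result is small and free by (F1).

Call a trunk node \emph{special} if it has zero or two children in the trunk. Since $\tau$ is narrow, there are fewer than $2^{n+1}$ special nodes. The trunk therefore splits into fewer than $2^{n+1}$ downward paths, each having a special node at its end and nowhere else. At each step of such a path the other child is a twig.

\paragraph*{Flattening the paths}
Define a 2-VASS whose states are the nonterminals and some auxiliary states. For each rule $X'\to YZ$ it has the following pairs of transitions, each pair with its own auxiliary state:
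\begin{align*}
X'&\xrightarrow{(-a,0)}\cdot\xrightarrow{(b,0)}Z &&\text{for each available }(Y,a,b),\\
X'&\xrightarrow{(0,-b)}\cdot\xrightarrow{(0,a)}Y &&\text{for each available }(Z,a,b).
\end{align*}
Its number of states and its updates are exponential. Reading triples as configurations, each of our paths is a run of this 2-VASS.

Conversely, let the first transition of a pair stand for the context made of the rule and the available witness, and the second for the one-node context. Then a run between two triples stands for a context that turns any witness of the last triple into a witness of the first. Cycles of the automaton stand for cycles of the grammar.

Replace each path by a run with the same endpoints given by Proposition~\ref{prop:lps}. At special nodes that are inner nodes of $\tau$, keep the rule and use available witnesses for twigs. Special nodes that are leaves of $\tau$ are free, and for them we use Lemma~\ref{lem:constant}(b). This gives a witness of $(X,x,y)$. It is built by exponentially many new items together with exponentially many powers of cycles, with exponents $k_1,\dots,k_l$. None of these cycles depends on the exponents. Omitting trivial powers, we may assume that all $k_i\ge1$.

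\paragraph*{Bounding the exponents}
The yield of this witness has the form
\[
w_0\,u_1^{k_{i_1}}\,w_1\cdots u_{2l}^{k_{i_{2l}}}\,w_{2l},
\]
where each exponent occurs once for each side of its cycle. Every $w_h$ and $u_h$ is a concatenation of exponentially many terminals and yields of available witnesses. The effect and the least prefix effect of an available witness are at most $CK$ in absolute value. So these two numbers are exponential for all $w_h$ and $u_h$.

Regard the exponents as unknowns. The counter value before each factor is an affine function of them. For $k\ge1$, a word $u^k$ is valid at a given value exactly when the first and the last copy of $u$ are valid at their respective inputs. The requirements that all $k_i\ge1$, that the yield be valid at $x$, and that its effect be $y-x$ thus form a solvable system of exponentially many linear constraints. Its coefficients and constants are at most $y+2^{\poly(n)}$ in absolute value.

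By Proposition~\ref{prop:ilp}, there is a solution whose entries have at most $2^{\poly(n)}\log(y+2)$ bits. We take these exponents and build the powers by repeated squaring. \qed

\section{Proof of Lemma~\ref{lem:hard}}\label{sec:hard}

In this section we do not use the normal form, and we reuse letters from the previous sections. A rational number is \emph{short} if its numerator and denominator have polynomially many bits.

Czerwi\'nski, Lasota, Lazi\'c, Leroux and Mazowiecki~\cite{CLL20} obtained doubly-exponential shortest runs in 4-VASS from exponentially many fractions greater than $1$ whose product is short. One final comparison then forces all the weak multiplications to be exact. We implement their idea with one counter, letting the pushdown make the comparison. For hardness we allow a small error in the comparison, and use the multiplications to read information from the initial value.

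\subsection{Weak multiplication}

Let $f=p/q\ge1$ be in lowest terms. A \emph{step} of \emph{ratio} $f$ and \emph{load} $j\in\N$ is a word consisting of nonpositive terminals with sum $-qj$, followed by nonnegative terminals with sum $pj$. It is valid at $x$ exactly when $qj\le x$. The rules
\[
M_f\to(-q)\,M_f\,p\qquad\qquad M_f\to0
\]
generate a step of ratio $f$ for every load.

Consider a sequence of steps that is valid at $x_0$. Between two steps, the \emph{ideal value} $z$ is $x_0$ times the product of the ratios so far. The \emph{deficit} is $z-x$, where $x$ is the actual counter value. After one more step the deficit becomes
\begin{equation}\label{eq:deficit}
(z-x)+(f-1)(z-qj).
\end{equation}
Since $qj\le x$, it follows by induction that the deficit is nonnegative and never decreases.

A step is \emph{greedy} if $j=\lfloor x/q\rfloor$. In that case~\eqref{eq:deficit} is at most $f(z-x)+p$. Hence $h$ greedy steps, whose ratios have numerators at most $p_{\max}$ and product $\rho$, end with a deficit of at most $\rho h p_{\max}$.

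The next claim lets us multiply by a large power of $g$, up to a short factor, even when $g<1$.

\begin{claim}\label{cl:power}
Let $e\ge0$ and $q\ge\max(1,4e)$ be integers and let $g$ be a positive rational with $1/2\le g^e\le2$, all given in binary. In polynomial time one can compute a positive multiple $s\le4$ of $1/(2q)$ and a thin grammar $\Pow(g,e)$ with the following property. It generates sequences of at most $2e$ steps, with a fixed sequence of ratios and arbitrary loads. Each ratio is at most $1+1/q$, and their product is $g^es$.
\end{claim}

\begin{proof}
We use repeated squaring with rounding. Put $s_0=1$, and let $\Pow(g,0)$ generate the empty word. For $e=2e'+b\ge1$ with $b\in\{0,1\}$, let $s_e$ be $s_{e'}^2g^{-b}$ rounded up to a multiple of $1/(2q)$. Put $f_e=s_e/(s_{e'}^2g^{-b})$ and add the rule
\[
\Pow(g,e)\to\Pow(g,e')\ \Pow(g,e')\ M_{f_e}.
\]
By induction, $s_e\ge s_{e'}^2g^{-b}\ge g^{-e}\ge1/2$, so $1\le f_e\le1+1/q$. Also by induction, there are at most $2e-1$ steps for $e\ge1$, and their ratios have product $g^es_e$. Thus $g^es_e\le(1+1/q)^{2e}\le2$, which gives $s_e\le4$. All the numbers involved are therefore short, and the recursion has logarithmic depth.
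\end{proof}

\subsection{Large derivations}

We prove part~(a). Put $e=2^m$, $q=4e$ and $\eta=1+1/(2e)$. Let $\Body$ generate $e$ copies of $M_\eta$, by repeated doubling, followed by $\Pow(1/\eta,e)$. By Claim~\ref{cl:power}, the product $\rho$ of all its ratios is a multiple of $1/\Lambda$, where $\Lambda=8e$. Add the rules
\[
S\to\Lambda\ S\ (-\rho\Lambda)\qquad\qquad S\to\Lambda\ \Body\ (-\rho\Lambda).
\]
The grammar is thin and has size polynomial in $m$. Its words first add $\Lambda u$ for some $u\ge1$, then perform $\Body$, and finally subtract $\rho\Lambda u$. Such a word leads from $0$ to $0$ exactly when its $\Body$ part is valid at $\Lambda u$ and ends with deficit zero.

Greedy steps achieve this if $u$ is divisible by the product of the denominators of all the steps. Conversely, if the final deficit is zero, then it is zero throughout, so the ideal value $\Lambda u\eta^e$ is an integer. Hence $(2e)^e$ divides $8eu$, and $u\ge2^e$. The derivation has at least $u$ nodes.

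\subsection{Hardness}

We prove part~(b) by reduction from the following \nexp-complete tiling problem~\cite[Chapter~20]{Pap94}. We are given tiles $0,\dots,k-1$, horizontal and vertical compatibility relations, and a number $N\ge2$ in binary. The question is whether the $N\times N$ square can be tiled compatibly with tile $0$ in its first cell.

Number the cells row by row, starting from $0$. For $i<N^2$, let $A_i$ be the set of triples of tiles $(t,t',t'')$ such that
\begin{itemize}
\item $(t,t')$ is horizontally compatible, unless $i$ is in the last column;
\item $(t,t'')$ is vertically compatible, unless $i$ is in the last row;
\item $t=0$ if $i=0$.
\end{itemize}
A tiling exists if and only if some sequence of tiles $t_0,\dots,t_{N^2+N-1}$ satisfies
\begin{equation}\label{eq:tiling}
(t_i,t_{i+1},t_{i+N})\in A_i\qquad\text{for all }i<N^2.
\end{equation}

\paragraph*{Encoding a sequence by a number}
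Put $Q=3kN^2$ and $\eta=1+1/Q$, so that $\eta^{N^2}\le2$. For $u\in\N$, let $\theta_i(u)$ be the fractional part of $\eta^iu/Q$. The number $u$ encodes the sequence of tiles $\lfloor k\theta_i(u)\rfloor$. Every sequence has an encoding, even with a safety margin.

\begin{claim}\label{cl:encode}
For every finite sequence of tiles $t_0,t_1,\dots$ there is $u\in\N$ such that $3t_i+1\le3k\,\theta_i(u)<3t_i+2$ for all $i$.
\end{claim}

\begin{proof}
Adding $Q^i$ to $u$ increases $\eta^hu/Q$ by $(Q+1)^hQ^{i-h-1}$. This is an integer for $h<i$, and it is $1/Q$ modulo $1$ for $h=i$. So we can adjust $\theta_0,\theta_1,\dots$ in turn without disturbing the earlier values. Each can be placed in its target interval, whose length is $1/(3k)\ge1/Q$.
\end{proof}

\paragraph*{Probes and rounds}
Put $q=22NQ$ and use this $q$ in Claim~\ref{cl:power}. For an offset $d\in\{0,1,N\}$ and a tile $t$, the nonterminal $\Test(d,t)$ will generate a single step of ratio $(q+1)/q$, with a restriction on the load specified later. Define
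\[
\Probe(d,t)\to\Pow(\eta,d)\ \Test(d,t)\ \Pow(1/\eta,d).
\]
In the product $r_d$ of the ratios of a probe, the factors $\eta^d$ and $\eta^{-d}$ cancel. So $r_d$ is short, and it does not depend on $t$. Three probes with offsets $0,1,N$ have at most $4N+7\le11N$ steps in total. Hence $r_0r_1r_N\le(1+1/q)^{11N}\le\eta$, and $f=\eta/(r_0r_1r_N)$ is a short rational that is at least $1$. For each of the at most five distinct sets $A$ among the $A_i$, and for each $(t,t',t'')\in A$, add the rule
\[
\Round_A\to\Probe(0,t)\ \Probe(1,t')\ \Probe(N,t'')\ M_f .
\]
The ratios in a round have product exactly $\eta$. Let $\Body$ generate
\[
\Round_{A_0}\ \Round_{A_1}\cdots\Round_{A_{N^2-1}}\ \Pow(1/\eta,N^2).
\]
All rows except the first and last are alike, and so are all cells of a row except its first and last. Polynomially many rules therefore suffice, by repeated doubling.

All words of $\Body$ have the same sequence of ratios. There are at most $14N^3$ of them, and their product $\rho$ is short and at most $4$. Let $p_{\max}$ be their largest numerator, and put $D=56N^3p_{\max}$. From any initial value, greedy steps with these ratios end with a deficit of at most~$D$.

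\paragraph*{Tests}
The ratios preceding the test with offset $d$ in round $i$ have product $\eta^{i+d}c_d$, for a short positive rational $c_d$ that does not depend on $i$. Namely, $c_d$ is the number $s$ of $\Pow(\eta,d)$ times the numbers $r_{d'}$ of the earlier probes in the round. Compute a positive integer $\Lambda$ with polynomially many bits such that $\rho\Lambda$ is an integer and the three numbers
\[
\ell_d=\frac{\Lambda Qc_d}{3kq}
\]
are integers that are at least $D$. We let $\Test(d,t)$ allow exactly the loads $j$ with
\begin{equation}\label{eq:load}
3t\ell_d\ \le\ j\bmod3k\ell_d\ <\ (3t+2)\ell_d .
\end{equation}
To implement this, write $\langle b,Y\rangle$ for the word $(-bq)\,Y\,(b(q+1))$. Choose $b_1,\dots,b_h$, with $h=O(\log\ell_d)$, whose subset sums are exactly $0,\dots,2\ell_d-1$; consecutive powers of two and one remainder will do. With fresh nonterminals, take the rules
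\[
\Test(d,t)\to\langle3t\ell_d,Y_0\rangle,\qquad Y_0\to\langle3k\ell_d,Y_0\rangle\mid Y_1,
\]
\[
Y_i\to\langle b_i,Y_{i+1}\rangle\mid Y_{i+1}\quad(1\le i\le h),\qquad Y_{h+1}\to0 .
\]
Finally, the initial nonterminal has the rules
\[
S\to\Lambda\ S\ (-\rho\Lambda)\qquad\qquad S\to\Body\ D .
\]
The grammar is computable in polynomial time. It is thin, since the only recursion is through rules that put terminals around their own left-hand side.

\paragraph*{Correctness}
The value $0$ is coverable from $0$ if and only if, for some $u\in\N$, some word of $\Body$ is valid at $\Lambda u$ and ends with a deficit of at most $D$. We show that this happens exactly when a tiling exists.

Consider any sequence of steps with the ratios of $\Body$, whether or not it obeys~\eqref{eq:load}, that is valid at $\Lambda u$ and ends with a deficit of at most $D$. Let $z$ be the ideal value before the test with offset $d$ in round $i$, and let $j$ be the load of that test. By the definition of $\ell_d$,
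\begin{equation}\label{eq:phase}
z/q=3k\ell_d\cdot\eta^{i+d}u/Q\equiv3k\ell_d\,\theta_{i+d}(u)\pmod{3k\ell_d}.
\end{equation}
By~\eqref{eq:deficit}, this step increases the deficit by $z/q-j$. Therefore
\begin{equation}\label{eq:close}
0\le z/q-j\le D\le\ell_d .
\end{equation}

Suppose that the sequence is generated by $\Body$, and that the step comes from $\Test(d,t)$. Then \eqref{eq:load}, \eqref{eq:phase} and~\eqref{eq:close} give $3t\le3k\,\theta_{i+d}(u)<3t+3$, so $t=\lfloor k\theta_{i+d}(u)\rfloor$. Hence the tiles encoded by $u$ satisfy~\eqref{eq:tiling}.

Conversely, let $t_0,t_1,\dots$ satisfy~\eqref{eq:tiling}, and take $u$ from Claim~\ref{cl:encode}. Perform all steps greedily from $\Lambda u$. The final deficit is at most $D$, so~\eqref{eq:phase} and~\eqref{eq:close} apply. Together with Claim~\ref{cl:encode}, they show that the load of the test with offset $d$ in round $i$ satisfies~\eqref{eq:load} for $t=t_{i+d}$. So $\Body$ generates a word with exactly these loads, using the triple $(t_i,t_{i+1},t_{i+N})$ in round $i$. This completes the proof of Lemma~\ref{lem:hard}. \qed

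\section{Future research}\label{sec:future}

\paragraph*{Fixed index}
The grammars of Section~\ref{sec:hard} use repeated doubling, so their index grows with the instance. Theorem~\ref{thm:main} replaces the bound $\mathbf{F}_{2k}$ of~\cite{XF26} by \nexp{} for every index $k$, but it does not determine the complexity for a fixed $k$.

\paragraph*{Higher dimensions}
The proof of Lemma~\ref{lem:lowering} relies on the total order of counter values: a cycle of positive global effect either has nonpositive left effect or shows that its label is rising. We do not know a substitute for this alternative with two counters. Whether coverability for two-dimensional GVAS is elementary is a natural next question.

\appendix

\section{Proof of Lemma~\ref{lem:constant}}\label{app:constant}

We use the decomposition from the proof of Parikh's theorem~\cite{Par66}, as is also done in~\cite[Section~4]{BC25}. All bounds depend only on $n$, so they apply to the reverse grammar as well.

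\paragraph*{Decomposition}
Put $M=2^{3n(3n+1)+1}$, and consider a derivation in a grammar with $\nu\le3n$ nonterminals. If some branch has more than $\nu(\nu+1)$ nodes, take a subtree whose longest branch has exactly $\nu(\nu+1)+1$ nodes. Some label occurs $\nu+2$ times on that branch. This gives $\nu+1$ cycles of size at most $M$, which are disjoint if holes are not counted. Mark one node for each label of the whole derivation. One of the cycles has no marked node, and removing it preserves the set of labels.

Repeating this leaves a \emph{core} of size at most $M$ with the original set of labels. The removed cycles can be inserted into the core with arbitrary multiplicities.

\paragraph*{Small cycles for rising nonterminals}
Let $X$ be rising, and take an $X$-cycle that shows this. Tag each of its nodes as lying to the left of, on, or to the right of the path to the hole. The tagged cycle is a derivation over $3n$ labels, where the hole is given the terminal $0$. Decompose it as above.

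The core and each removed piece contribute a vector in $[-M,M]^2$ to the pair formed by the left effect and the global effect. We need multiplicities that make the first coordinate at least $0$ and the second at least $1$. This is a solvable system of two inequalities in at most $(2M+1)^2$ unknowns. By Proposition~\ref{prop:ilp}, there is a suitable $X$-cycle of size polynomial in $M$. Enlarge $M$ so that it also bounds this size, and put $C=5M^3$.

\paragraph*{Part (c)}
Among the removed cycles, take a minimal submultiset whose total effect is congruent modulo $p$ to that of all of them. It has fewer than $p$ members, since any $p$ integers include a nonempty subfamily with sum divisible by $p$. Inserting it into the core gives a derivation of size at most $Mp$, with the original labels and with effect congruent to $\Delta$.

\paragraph*{Part (a)}
If $\Delta>M$, then some removed cycle $\gamma$ has global effect $p\in[1,M]$. By the previous paragraph there is a derivation $\sigma$ of size at most $M^2$ that contains the label of $\gamma$ and has effect congruent to $\Delta$ modulo $p$. Every $\Delta'\ge M^2$ in this residue class is obtained by inserting at most $\Delta'+M^2$ copies of $\gamma$ at one node of $\sigma$.

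\paragraph*{Part (b)}
Suppose first that $|\Delta|\le M^2$. The total effect $s$ of the removed cycles satisfies $|s|\le M^2+M$. Take a minimal submultiset with total effect $s$. Order it by choosing a positive cycle when the partial sum is below $s$, and a negative one when it is above $s$. The partial sums are distinct by minimality, and they stay at distance less than $M$ from the interval between $0$ and $s$. So there are at most $M^2+3M$ cycles. The resulting derivation has size at most $C$, and is therefore also valid at $C$.

If $\Delta>M^2$, the construction from part~(a) has the required form, and its size is at most $M^2+M(\Delta+M^2)\le C(\Delta+1)$. The case $\Delta<-M^2$ is symmetric.

If $\Delta>M^2$ and $X$ is rising, use for $\gamma$ the small $X$-cycle found above. Take $\sigma$ from part~(c), with $p$ the global effect of $\gamma$, and insert $\gamma$ at the root. The yield is $u^kwv^k$, where $u$ and $uv$ have nonnegative effects, $|uv|\le M$ and $|w|\le M^2$. For $i\le k$, the prefixes $u^i$ have nonnegative effect and the prefixes $u^kwv^i$ have effect at least $-M^2$. Hence every prefix has effect at least $-M^2-M\ge-C$.

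\paragraph*{Part (d)}
The paths from the root to the two occurrences consist of a common segment and two separate segments. Removing cycles shortens each segment to at most $n$ nodes. Replace each subtree hanging off them by a derivation of height at most $n$. This leaves at most $3n2^n\le C$ terminals. \qed

\end{document}
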